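# Compact Homogeneous Real Hypersurfaces in $\mathbb C^n$ and an Open Embedding of $SL_2(\mathbb C)$ in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the groups $SL_2(\mathbb C)$ and $PSL_2(\mathbb C)$ are biholomorphic to domains in $\mathbb C^3$. It follows that every Morimoto–Nagano hypersurface $M^3_t$, $t>1$, has a real-analytic CR embedding in $\mathbb C^3$. This answers the question left open in 1963 in the classification of compact simply connected homogeneous hypersurfaces of $\mathbb C^n$. Embeddings were previously known for $t<\sqrt5/2$. For $n\ne7$ we also obtain the complete list without assuming simple connectivity.

**Keywords:** homogeneous hypersurface, CR embedding, affine quadric, holomorphic vector field, Lie algebra, density property.

**Contents**

Introduction

1. Basic definitions and known results
2. Statements of the theorems
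3. The scheme for constructing embeddings
4. The group $SL_2(\mathbb C)$
5. The group $PSL_2(\mathbb C)$
6. Final conclusions on compact homogeneous hypersurfaces

Appendix. The list of compact homogeneous hypersurfaces

References

## Introduction

Locally homogeneous real hypersurfaces were classified by É. Cartan [1] in $\mathbb C^2$. The classification in $\mathbb C^3$ was completed by Loboda [2]. A local list does not say which *compact* homogeneous hypersurfaces lie in $\mathbb C^n$, since a compact CR manifold may admit local embeddings and no global one.

The global problem was studied by Morimoto and Nagano [3]. Put
$$Q^n=\{\zeta\in\mathbb C^{n+1}:\ \zeta_1^2+\dots+\zeta_{n+1}^2=1\},\qquad M^n_t=\{\zeta\in Q^n:\ |\zeta|^2=t\},\quad t>1 .$$
They showed that a compact simply connected homogeneous real-analytic hypersurface in $\mathbb C^n$ is equivalent to the sphere, or to some $M^n_t$ with $n=3$ or $7$. They left open which of these exceptional manifolds actually embed in $\mathbb C^n$.

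Isaev [4] proved that no $M_t^7$ embeds in $\mathbb C^7$. For $n=3$ one can complexify the totally real embedding $S^3\to\mathbb C^3$ of Ahern and Rudin [5], which embeds $M^3_t$ for $t$ close to $1$. The best result we know of is also due to Isaev [6]: $M^3_t$ embeds for $1<t<\sqrt5/2$, and it immerses for all $t$. His maps are polynomial.

We show that a single transcendental map embeds all the $M^3_t$ at once. In fact the whole quadric $Q^3\cong SL_2(\mathbb C)$ is biholomorphic to a domain in $\mathbb C^3$, and so is $Q^3/\{\pm1\}$.

Part of our construction resembles an idea in [2], where it is credited to Beloshapka and Kossovskiy [7]: to straighten commuting holomorphic vector fields so that a tube structure appears, and to control the remaining fields by commutation relations. In [2] this is done near a point, whereas our construction is global. Straightening a commuting pair identifies a certain affine threefold with a complex tube $D\times\mathbb C$, and this tube embeds in $\mathbb C^3$. We move the two groups into the tube in several steps. The main steps straighten a field transversal to a family of threefolds and then use the Lie algebra generated by the complete fields of the general fibre.

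Several known ideas are used. Lemma 1 adapts the construction of Runge tubes by Forstnerič and Wold [8]. The combination of approximation by automorphisms with a Zariski open inclusion goes back to Wold [9]. The threefolds $z^ew-uv=1$ were studied by Dubouloz and Finston [10]. The passage from $e=1$ to $e=2$ was suggested by the symplectic flexibility results of [11], [12], although the proofs do not use them.

## 1. Basic definitions and known results

Real hypersurfaces are assumed connected and real-analytic.

**Definition 1.** A compact hypersurface is *homogeneous* if its group of CR automorphisms is transitive.

For complex manifolds of equal dimension we write $X\hookrightarrow Y$ if there is an injective holomorphic map $X\to Y$. Such a map is a biholomorphism onto an open set.

**Definition 2.** A holomorphic vector field is *complete* if its flow exists for all complex times. A Stein manifold has the *density property* if the Lie algebra generated by its complete fields is dense, in the compact-open topology, among all holomorphic fields.

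A complete field remains complete when multiplied by a first integral. Locally nilpotent derivations of the coordinate ring of an affine variety are complete fields.

The embeddings rest on four published facts.

**(A)** $\mathbb C^n$ has the density property for $n\ge2$ (Andersén–Lempert [13]).

**(B)** If $p$ is a nonconstant polynomial on $\mathbb C^m$ and $dp\neq0$ on $\{p=0\}$, then $\{uv=p\}\subset\mathbb C^{m+2}$ has the density property (Kaliman–Kutzschebauch [14]).

**(C)** Suppose that a field lies in the Lie algebra generated by the complete fields of $Y$, and that its flow exists on a compact set $K$ for real times in $[0,s]$. Then its time-$s$ map is a uniform limit on $K$ of automorphisms of $Y$ ([15, §4.8]).

**(D)** Let $Y$ be a smooth irreducible affine variety of dimension at least $2$ on which locally nilpotent derivations span every tangent space. Then the group generated by their flows is transitive, and the stabilizer of a point $y$ induces all of $SL(T_yY)$ ([16, Theorem 0.1 and §4]). In particular, this group is transitive on nonzero tangent vectors.

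The earlier results on our problem can be summarized as follows.

**THEOREM 1.1 ([3], [4]).** *A compact simply connected homogeneous hypersurface in $\mathbb C^n$, $n\ge2$, is CR equivalent to $S^{2n-1}$ or, when $n=3$, to some $M^3_t$. The manifolds $M^3_t$, $t>1$, are pairwise inequivalent.*

For the last assertion see also the references in [4].

## 2. Statements of the theorems

**THEOREM 2.1.** *Each of the complex manifolds $SL_2(\mathbb C)$ and $PSL_2(\mathbb C)$ is biholomorphic to a domain in $\mathbb C^3$.*

A linear change of variables turns $\zeta_1^2+\dots+\zeta_4^2$ into the determinant of a $2\times2$ matrix. Thus $Q^3\cong SL_2(\mathbb C)$ and $Q^3/\{\pm1\}\cong PSL_2(\mathbb C)$. Restricting the two embeddings gives the answer to the question of Morimoto and Nagano.

**THEOREM 2.2.** *For every $t>1$, both $M^3_t$ and $M^3_t/\{\pm1\}$ admit real-analytic CR embeddings in $\mathbb C^3$.*

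**THEOREM 2.3.** *Let $M\subset\mathbb C^n$, $n\ge2$, be a compact homogeneous hypersurface. Assume that $M$ is simply connected or that $n\ne7$. Then $M$ is CR equivalent to exactly one of the following:*

1. *the sphere $S^{2n-1}$;*
2. *$M^3_t$ with $t>1$ (here $n=3$);*
3. *$M^3_t/\{\pm1\}$ with $t>1$ (here $n=3$).*

*Every manifold in this list occurs.*

**Remark 1.** In an affine chart of $\mathbb{CP}^3$, the manifold $M^3_t/\{\pm1\}$ has the equation
$$1+|z_1|^2+|z_2|^2+|z_3|^2=t\,|1+z_1^2+z_2^2+z_3^2| .$$
This is the first family of Cartan type in the list of [2]. Hence this family and the sphere are exactly the entries of that list which have compact homogeneous realizations in $\mathbb C^3$.

**Remark 2.** The maps in Theorem 2.1 cannot be polynomial. An injective regular map would identify the group with an affine Zariski open subset of $\mathbb C^3$. Such a subset is either $\mathbb C^3$, which has $H_3=0$, or the complement of a hypersurface, which has infinite $H_1$. Both groups have $H_3\neq0$ and finite $H_1$.

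## 3. The scheme for constructing embeddings

We use two smooth affine surfaces,
$$B_0=\mathbb C^2_{u,z},\qquad B_1=\{(u,z,k)\in\mathbb C^3:\ (u+1)k=z^2-1\}.$$
On each of them the functions $u,z$ have a single common zero $o$, and they are local coordinates there. For $B=B_0$ or $B_1$, and $e=1$ or $2$, put
$$Y_e(B)=\{(b,w,v)\in B\times\mathbb C^2:\ z^ew-uv=1\}.\tag{3.1}$$
The flow of
$$\theta=u\,\partial_w+z^e\,\partial_v$$
makes $Y_e(B)$ a principal $(\mathbb C,+)$-bundle over $B\setminus\{o\}$. So $Y_e(B)$ is a smooth irreducible affine threefold. Note that $Y_1(B_0)=SL_2(\mathbb C)$.

Let $D$ be the smooth surface $\{fg=h^3-h\}\subset\mathbb C^3_{f,g,h}$. We shall construct the chains
$$SL_2(\mathbb C)=Y_1(B_0)\hookrightarrow Y_2(B_0)\hookrightarrow D\times\mathbb C\hookrightarrow\mathbb C^3,\tag{3.2}$$
$$PSL_2(\mathbb C)\hookrightarrow Y_1(B_1)\hookrightarrow Y_2(B_1)\hookrightarrow D\times\mathbb C\hookrightarrow\mathbb C^3.\tag{3.3}$$

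### 3.1. Straightening a field transversal to a family

**LEMMA 1.** *Let $W$ be a Stein manifold, let $\tau:W\to\mathbb C$ be a holomorphic function without critical points, and put $W_0=\tau^{-1}(0)$. Suppose there is a biholomorphism*
$$(\tau,\pi):W\setminus W_0\to\mathbb C^*\times Y,$$
*where $Y$ is connected and has the density property. Then $W_0\hookrightarrow Y$.*

*Proof.* By Cartan's Theorem B there is a holomorphic field $\Xi$ on $W$ with $\Xi\tau=1$. Let $\varphi_s$ be its local flow. For real $s>0$, let $U_s\subset W_0$ be the open set of points whose trajectory exists on $[0,s]$. These sets increase to $W_0$ as $s\downarrow0$.

The flow $\varphi_s$ sends $U_s$ injectively into the fibre $\tau=s$. Hence
$$j_s=\pi\circ\varphi_s:U_s\to Y$$
is injective and holomorphic. On $\mathbb C^*\times Y$ we have $\Xi=\partial_\tau+\eta_\tau$, where each $\eta_\tau$ is a holomorphic field on the *whole* of $Y$. The curves $s\mapsto j_s(x)$ are trajectories of the time-dependent field $\eta_s$.

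We claim the following.

$(*)$ *If $0<s'<s$ and $K\subset U_s$ is compact, then $j_s$ is a uniform limit on $K$ of maps $A\circ j_{s'}$ with $A\in\operatorname{Aut}Y$.*

Indeed, the points $j_\sigma(x)$, with $x\in K$ and $s'\le\sigma\le s$, form a compact subset of $Y$. Fix a compact neighbourhood of it and divide $[s',s]$ into short intervals. On each interval replace $\eta_\sigma$ by a time-independent field that lies in the Lie algebra generated by complete fields and is uniformly close to $\eta_\sigma$ on this neighbourhood. This is possible by the density property.

By continuous dependence of solutions of differential equations, the composition of the resulting flows sends $j_{s'}(x)$ as close to $j_s(x)$ as we wish, uniformly for $x\in K$. Applying (C) to each of these finitely many flows, on slightly enlarged compact sets, proves $(*)$.

Now fix a complete Riemannian metric on $Y$. Exhaust $W_0$ by compact sets $K_i\subset\operatorname{int}K_{i+1}$, and choose $s_1>s_2>\dots>0$ with $K_{i+1}\subset U_{s_i}$. We construct maps $F_i=A_i\circ j_{s_i}$ with $A_i\in\operatorname{Aut}Y$, starting from $A_1=\mathrm{id}$ and $\varepsilon_0=1$.

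The map $F_i$ is biholomorphic near $K_{i+1}$. By the Cauchy estimates there is a positive $\varepsilon_i<\varepsilon_{i-1}/2$ such that every holomorphic map within $2\varepsilon_i$ of $F_i$ on $K_{i+1}$ is injective on $K_i$. By $(*)$ and the continuity of $A_i$, we can choose $A_{i+1}$ so that $F_{i+1}$ is within $\varepsilon_i$ of $F_i$ on $K_{i+1}$.

The sequence $F_i$ converges locally uniformly to a holomorphic map $F:W_0\to Y$, and $F$ is within $2\varepsilon_i$ of $F_i$ on $K_{i+1}$. So $F$ is injective on every $K_i$, and hence on $W_0$. $\square$

The first application is a special case of [8].

**Proposition 3.1.** $D\times\mathbb C\hookrightarrow\mathbb C^3$.

*Proof.* Put $P=fg-h^3+h$ and $W=\{\tau y=P\}\subset\mathbb C^5$. Since $dP\ne0$ on $D$, the forms $d(\tau y-P)$ and $d\tau$ are independent along $W$. So $W$ is smooth and $\tau$ has no critical points on it. The functions $(\tau,f,g,h)$ identify $W\setminus W_0$ with $\mathbb C^*\times\mathbb C^3$, and $W_0=D\times\mathbb C$. Apply (A) and Lemma 1. $\square$

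### 3.2. Straightening a commuting pair

Let $x_i=a_i/b_i$, $i=1,2,3$, be the coordinates on $(\mathbb{CP}^1)^3$. Consider the complement of the closure of the plane $x_1+x_2+x_3=0$:
$$N=\{(a_1b_2+b_1a_2)\,b_3+b_1b_2\,a_3\ne0\}\subset(\mathbb{CP}^1)^3.\tag{3.4}$$
The fields $\partial_{x_1}-\partial_{x_3}$ and $\partial_{x_2}-\partial_{x_3}$ commute on $N$ and have the first integral
$$f=\frac1{x_1+x_2+x_3}.$$

**LEMMA 2.** *$N$ is biholomorphic to $D\times\mathbb C$.*

*Proof.* At a point of $N$ at most one coordinate $x_i$ is infinite. So $N=N_1\cup N_2\cup N_3$, where $N_i$ is the set on which the two coordinates other than $x_i$ are finite. These two coordinates, together with $f$, identify $N_i$ with $\mathbb C^3$. In each of the three charts our pair of fields has constant coefficients.

We glue the charts by a form of Danielewski's trick (see [17]). On $\{f\ne0\}$ put
$$h=f\,(x_1-x_2),\qquad g=\frac{h^3-h}{f},\qquad y=x_1+x_2-\frac{h^2}{f}.$$
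The map $\Psi=(f,g,h,y)$ is a bijection of $N\cap\{f\neq0\}$ onto $(D\times\mathbb C)\cap\{f\neq0\}$. The rest of $D\times\mathbb C$ consists of the three planes $f=0$, $h\in\{0,1,-1\}$, each with coordinates $(g,y)$.

On $N_3$ we have
$$g=(x_1-x_2)(h^2-1),\qquad y=x_1+x_2-f(x_1-x_2)^2 .$$
Thus $\Psi$ is holomorphic there. At $f=0$ we get $(h,g,y)=(0,\ x_2-x_1,\ x_1+x_2)$.

On $N_1$ put $r=2x_2+x_3$. Since $x_1=1/f-x_2-x_3$, we have
$$h=1-fr,\qquad g=-rh(h+1),\qquad y=2r-x_3-fr^2 .$$
Again $\Psi$ is holomorphic. At $f=0$ we get $(h,g,y)=(1,\ -2r,\ 2r-x_3)$.

The chart $N_2$ is obtained by exchanging $x_1$ and $x_2$, which changes the signs of $h$ and $g$.

Hence $\Psi$ maps the three planes $N_i\cap\{f=0\}$ bijectively onto the three planes above. It is therefore a holomorphic bijection $N\to D\times\mathbb C$. $\square$

**Proposition 3.2.** *$Y_2(B_\varepsilon)\hookrightarrow D\times\mathbb C$ for $\varepsilon=0,1$.*

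*Proof.* Put $\ell=a_1a_2-\varepsilon b_1b_2$. By the Segre embedding, the functions
$$\alpha=a_1b_2/\ell,\qquad\beta=b_1a_2/\ell,\qquad\gamma=b_1b_2/\ell$$
identify $\{\ell\ne0\}\subset(\mathbb{CP}^1)^2$ with the affine surface $\alpha\beta=\gamma(1+\varepsilon\gamma)$. Set
$$u=\alpha+\beta+2\varepsilon\gamma,\qquad z=\alpha-\beta .$$
For $\varepsilon=0$ these functions identify the surface with $B_0$. For $\varepsilon=1$ they identify it with $B_1$ once we add $k=\alpha+\beta-2\gamma-1$.

Normalize the pair $(a_3,b_3)$ in (3.4). The open subset $N\cap\{\ell\neq0\}$ becomes
$$\{(\alpha+\beta)\,b_3+\gamma\,a_3=1\}\subset B_\varepsilon\times\mathbb C^2.\tag{3.5}$$
In both cases
$$z^2=(u-4\varepsilon\gamma)\,u-4\gamma .$$
So the pair $(u,z^2)$ is obtained from $(\alpha+\beta,\gamma)$, through $(u,\gamma)$, by a matrix in $GL_2(\mathbb C[B_\varepsilon])$. A fibrewise linear change of $(a_3,b_3)$ therefore turns (3.5) into the equation $z^2w-uv=1$. Thus $Y_2(B_\varepsilon)$ is isomorphic to an open subset of $N$, and Lemma 2 applies. $\square$

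## 4. The group $SL_2(\mathbb C)$

**Proposition 4.1.** *Let $B=B_0$ or $B_1$. If $Y_2(B)$ has the density property, then $Y_1(B)\hookrightarrow Y_2(B)$.*

*Proof.* On $W=B\times\mathbb C^2_{w,v}$ consider
$$\tau=z^2w-uv-z .$$
The derivatives of $\tau$ in $w$ and $v$ vanish together only over the point $o$. There $d\tau=-dz-v\,du\ne0$. So $\tau$ has no critical points.

The function
$$\rho(z,\tau)=\frac{\tau\exp(z/\tau)-\tau-z}{z^2}$$
is holomorphic on $\mathbb C\times\mathbb C^*$. For fixed $\tau\neq0$, consider the automorphism of $B\times\mathbb C^2$ given by
$$w'=\frac{w+\rho(z,\tau)}{\tau\exp(z/\tau)},\qquad v'=\frac{v}{\tau\exp(z/\tau)} .$$
It transforms the equation $z^2w-uv=z+\tau$ into $z^2w'-uv'=1$. Hence $W\setminus W_0\cong\mathbb C^*\times Y_2(B)$ over $\mathbb C^*$. By Lemma 1, $W_0\hookrightarrow Y_2(B)$.

Finally, the map
$$(b,w,v)\mapsto(b,w,zv)$$
sends $Y_1(B)$ into $W_0$, because $z^2w-u\,zv-z=z(zw-uv-1)$. It is injective: for $z\ne0$ we recover $v$ by division, and for $z=0$ the equation of $Y_1(B)$ gives $v=-1/u$. Thus $Y_1(B)\hookrightarrow W_0$. $\square$

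*Proof of Theorem 2.1 for $SL_2(\mathbb C)$.* The threefold $Y_2(B_0)$ has the equation $uv=z^2w-1$, so it has the density property by (B). Propositions 4.1, 3.2 and 3.1 give the three arrows of (3.2). $\square$

Together with Theorem 1.1, this already solves the problem of Morimoto and Nagano.

## 5. The group $PSL_2(\mathbb C)$

### 5.1. The Lie algebra generated by the complete fields on $Y_e(B_1)$

**Proposition 5.1.** *The threefolds $Y_1(B_1)$ and $Y_2(B_1)$ have the density property.*

*Proof.* We follow the method of Kaliman and Kutzschebauch [18]. Write $Y=Y_e(B_1)$ and $R=\mathbb C[Y]$. Let $\mathfrak L$ be the Lie algebra generated by the complete algebraic fields on $Y$. We first find a nonzero $R$-module inside $\mathfrak L$, using the identity
$$[X,mZ]-[mX,Z]=X(m)\,Z+Z(m)\,X,\tag{5.1}$$
which holds for any fields $X,Z$ and any function $m$.

Put $Y'=Y\cap\{u\ne-1\}$ and $Y''=Y\cap\{u\ne0\}$. Let $\mathfrak L_0$, $\mathfrak L'$, $\mathfrak L''$ be the Lie algebras generated by the complete algebraic fields *annihilating $u$* on $Y$, $Y'$, $Y''$ respectively. All three are $\mathbb C[u]$-modules.

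*Step 1: the set $Y'$.* Here $k$ can be eliminated, so that $Y'=\{z^ew-uv=1,\ u\ne-1\}$. Put $\Lambda=\mathbb C[u,(u+1)^{-1}]$. Besides $\theta$ we have the complete fields
$$E=z\,\partial_z-e\,w\,\partial_w,\qquad \xi=u\,\partial_z+e\,z^{e-1}w\,\partial_v .$$

Apply (5.1) with $X=aE$, where $a\in\Lambda[v]$, and with $Z=z^j\theta$, $m=v$. The fields $X$, $mX$ and $Z$ are complete fields multiplied by first integrals. The field $mZ$ is complete because it is an affine field on each orbit of $\theta$. The right side of (5.1) equals $z^{e+j}aE$. Hence
$$z^e\Lambda[v,z]\,E\subset\mathfrak L'.\tag{5.2}$$

Now let $c\in z^{2e}\Lambda[v,z]$. Since $z^ew=1+uv$, both $cE$ and $wcE$ lie in $\mathfrak L'$ by (5.2). All the fields $w^j\xi$ are complete. Applying (5.1) with $X=cE$, $Z=w^j\xi$, $m=w$ gives $-e\,c\,w^{j+1}\xi\in\mathfrak L'$. Therefore
$$z^{2e}w\,\mathbb C[Y']\,\xi\subset\mathfrak L'.\tag{5.3}$$

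*Step 2: the set $Y''$.* Here $v$ can be eliminated, so that $Y''=(B_1\cap\{u\ne0\})\times\mathbb C_w$. In these product coordinates, $\partial_w$ and
$$\xi''=(u+1)\,\partial_z+2z\,\partial_k$$
are commuting locally nilpotent derivations. Apply (5.1) with $X=a\,\partial_w$, where $a$ is any regular function on the first factor, and with $Z=w^j\xi''$, $m=w$. The four fields $X,mX,Z,mZ$ are complete, and the right side equals $aw^j\xi''$. Therefore
$$\mathbb C[Y'']\,\xi''\subset\mathfrak L''.\tag{5.4}$$

*Step 3: gluing.* On $Y'\cap Y''$, in the coordinates $(u,z,w)$, we have $(u+1)\xi=u\xi''$. These two expressions define a regular field $\nu$ on $Y$. By (5.3) and (5.4), each field $X\in z^{2e}wR\,\nu$ belongs both to $\mathfrak L'$ and to $\mathfrak L''$.

Multiply a generator of $\mathfrak L'$ by a high power of $u+1$. The result is regular on $Y$, vanishes on $\{u=-1\}$, and is complete. The bracket is $\mathbb C[u]$-bilinear on fields annihilating $u$, so $(u+1)^lX\in\mathfrak L_0$ for large $l$. In the same way $u^lX\in\mathfrak L_0$ for large $l$. The polynomials $u^l$ and $(u+1)^l$ are coprime, so $X\in\mathfrak L_0$. Thus
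$$0\ne z^{2e}wR\,\nu\subset\mathfrak L.\tag{5.5}$$

*Step 4: locally nilpotent derivations span every tangent space of $Y$.* The matrix
$$x=\begin{pmatrix}z&-k\\u+1&-z\end{pmatrix}$$
identifies $B_1$ with the adjoint orbit $\{\det x=-1\}\subset\mathfrak{sl}_2$. For a nilpotent matrix $A$, the field $x\mapsto[A,x]$ is locally nilpotent and annihilates the function $\lambda_A(x)=\operatorname{tr}A(x-o)$.

The set $\{\lambda_A\ne0\}$ is affine and does not contain $o$, so the principal $(\mathbb C,+)$-bundle $Y$ is trivial over it. Our field therefore lifts to a locally nilpotent derivation of $R[\lambda_A^{-1}]$. After multiplication by a power of $\lambda_A$, the lift is a locally nilpotent derivation of $R$.

Fix $x\ne o$. The matrices $A$ with $\lambda_A(x)\neq0$ form a dense open subset of the nilpotent cone, so they span $\mathfrak{sl}_2$. The corresponding vectors $[A,x]$ span $T_xB_1$. The lifted derivations, together with $\theta$, therefore span the tangent space at every point over $x$.

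*Step 5: conclusion.* Take the sum of the images of the module (5.5) under all algebraic automorphisms of $Y$. This is an $R$-module contained in $\mathfrak L$. By Step 4 and (D), its values fill every tangent space. By Nakayama's lemma it contains all algebraic fields. On a smooth affine variety these are dense among the holomorphic fields. $\square$

### 5.2. A family whose special fibre contains $PSL_2(\mathbb C)$

**Proposition 5.2.** $PSL_2(\mathbb C)\hookrightarrow Y_1(B_1)$.

*Proof.* Let
$$\widetilde W=\{(p_1,p_2,q_1,q_2,r,s)\in\mathbb C^6:\ p_1r+q_1s=1\}\cong SL_2(\mathbb C)\times\mathbb C^2 .$$
Let $\mathbb C^*$ act on it by
$$(p,q,r,s)\mapsto(\lambda p,\ \lambda^{-1}q,\ \lambda^{-1}r,\ \lambda s).$$
The quotient $W$ is a vector bundle of rank two over the affine surface $SL_2(\mathbb C)/\mathbb C^*$. So it is a Stein manifold of dimension four.

The function $\tau=p_1q_1+p_2q_2$ descends to $W$. It has no critical points, because $(p,q):\widetilde W\to\mathbb C^4$ is a submersion whose image omits the origin. The substitution $(q,s)\mapsto(q/\tau,\ \tau s)$ identifies $W\setminus W_0$ with $\mathbb C^*\times W_1$, where $W_1=\{\tau=1\}$.

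We show that $W_1\cong Y_1(B_1)$. The quotient $\{p_1q_1+p_2q_2=1\}/\mathbb C^*$ is the surface of matrices $(p_iq_j)$ with trace $1$ and determinant $0$. The functions
$$u=(p_1+p_2)(q_2-q_1)-1,\qquad z=p_1q_2+p_2q_1,\qquad k=(p_1-p_2)(q_1+q_2)$$
come from affine coordinates on the space of matrices of trace $1$. In these coordinates $4\det=(u+1)k-z^2+1$. So this quotient is $B_1$.

On $\tau=1$ we can write
$$z=p_1(q_1+q_2)+q_1(p_2-p_1),\qquad u=p_1(q_2-q_1)-q_1(p_1+p_2).$$
Define $w,v$ by the linear system
$$r=(q_1+q_2)\,w-(q_2-q_1)\,v,\qquad s=(p_2-p_1)\,w+(p_1+p_2)\,v .$$
Its determinant is $2\tau=2$. The functions $w,v$ are $\mathbb C^*$-invariant, and $p_1r+q_1s=zw-uv$. Hence $W_1\cong Y_1(B_1)$. By Proposition 5.1 and Lemma 1, $W_0\hookrightarrow Y_1(B_1)$.

Finally, send a matrix with entries $a,b,c,d$, where $ad-bc=1$, to the class of the point
$$p=(a,b),\qquad q=(b,-a),\qquad r=d,\qquad s=-c .$$
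This class lies in $W_0$. Suppose that two such points differ by $\lambda\in\mathbb C^*$. Since $q$ is nonzero and depends linearly on $p$, we get $\lambda=\lambda^{-1}$. So two matrices have the same image exactly when they agree up to sign. Thus $PSL_2(\mathbb C)\hookrightarrow W_0$. $\square$

Propositions 5.2, 4.1 (with 5.1), 3.2 and 3.1 give the four arrows of (3.3). This completes the proofs of Theorems 2.1 and 2.2.

## 6. Final conclusions on compact homogeneous hypersurfaces

For simply connected $M$, Theorem 2.3 follows from Theorems 1.1 and 2.2. For the general case we need the following known description (see [3], [19], [20]). We recall how it follows from standard theorems.

Let $\Sigma$ be a compact symmetric space of rank one. Complexified geodesics identify its complexification $\Sigma^{\mathbb C}$ with $T\Sigma$. A *Grauert tube* is the set of tangent vectors of length less than a given finite number. For $\Sigma=S^n$ and $\Sigma=\mathbb{RP}^n$, the boundaries of these tubes are $M^n_t$ and $M^n_t/\{\pm1\}$ respectively.

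**Proposition 6.1.** *Let $M\subset\mathbb C^n$, $n\ge2$, be a compact homogeneous hypersurface. Then the bounded domain $\Omega$ enclosed by $M$ is biholomorphic to the ball or to a Grauert tube. The biholomorphism extends to a CR equivalence of the boundaries.*

*Proof.* The domain $\Omega$ is strictly pseudoconvex at a boundary point farthest from the origin. By homogeneity and connectedness it is strictly pseudoconvex everywhere. By the Hartogs–Bochner theorem, CR automorphisms of $M$ extend to automorphisms of $\Omega$. Biholomorphisms between strictly pseudoconvex domains extend smoothly to the boundaries (Fefferman). Moreover, either $\Omega$ is biholomorphic to the ball, or $\operatorname{Aut}\Omega$ is a compact Lie group acting smoothly on $\overline\Omega$ (Wong–Rosay). For these facts see [21].

In the second case the identity component $K$ of $\operatorname{Aut}\Omega$ is transitive on $M$. So it has orbits of real codimension one in $\Omega$. By Heinzner's theorem [22], $\Omega$ is a $K$-invariant domain in a connected Stein $K^{\mathbb C}$-manifold $X$. Invariant holomorphic functions on $X$ are constant on a real hypersurface, and hence constant.

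By the holomorphic slice theorem [22], [23], it follows that $X=K^{\mathbb C}\times_{L^{\mathbb C}}V$, where $L\subset K$ is a closed subgroup and $V$ is a complex $L$-module. By the Mostow decomposition, $X$ is $K$-equivariantly diffeomorphic to $K\times_L(\mathfrak k/\mathfrak l\oplus V)$. The norms on the two summands are invariant and there are orbits of codimension one, so one summand is zero.

If $\mathfrak k=\mathfrak l$, then $X=V$ and the orbits are concentric spheres. If $V=0$, then $L$ is transitive on the unit sphere of $\mathfrak k/\mathfrak l$. In that case $\Sigma=K/L$ is a symmetric space of rank one [24, §8.12], $X=\Sigma^{\mathbb C}$, and the orbits are the sphere bundles.

In either case $\Omega$ is given by an interval of radii. This interval contains $0$, since a Stein manifold of dimension at least two has only one end. It is bounded, since $X$ contains entire curves and $\Omega$ does not. $\square$

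*Proof of Theorem 2.3.* Suppose that $M$ is not equivalent to the sphere. By Proposition 6.1, $M$ is equivalent to the boundary of a Grauert tube over some $\Sigma$. The zero section gives a totally real embedding of the $n$-dimensional manifold $\Sigma$ in $\mathbb C^n$. Hence $T\Sigma\otimes\mathbb C$ is trivial, and the normal bundle of $\Sigma$ is isomorphic to $T\Sigma$.

An oriented closed submanifold of Euclidean space has zero normal Euler class. This excludes the even-dimensional spheres and the complex, quaternionic and octonionic projective spaces, all of which have positive Euler characteristic.

If $\Sigma=S^n$ with $n$ odd, then $M\cong M^n_t$ is simply connected. Theorem 1.1 gives $n=3$.

If $\Sigma=\mathbb{RP}^n$, let $H$ be the complexified tautological line bundle. Triviality of $T\Sigma\otimes\mathbb C$ gives $(n+1)(H-1)=0$ in $\widetilde K(\mathbb{RP}^n)$. The element $H-1$ has order $2^{\lfloor n/2\rfloor}$ [25], so $n=3$ or $n=7$. For $n=7$ the manifold $M\cong M^7_t/\{\pm1\}$ is not simply connected, and this case is excluded by the hypothesis.

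Thus $M$ is in the list. The three types are topologically distinct. Within each of the two families, inequivalence follows from Theorem 1.1 by passing to universal covers. All the listed manifolds occur by Theorem 2.2. $\square$

**Remark.** The only compact homogeneous hypersurfaces that could lie outside this list are the manifolds $M_t^7/\{\pm1\}$. We do not decide whether they embed in $\mathbb C^7$. They are not simply connected, so they are not part of the Morimoto–Nagano problem.

## Appendix. The list of compact homogeneous hypersurfaces

| Ambient space | Hypersurface | Fundamental group | Enclosed domain |
|---|---|---|---|
| $\mathbb C^n$, $n\ge2$ | $S^{2n-1}$ | trivial | ball |
| $\mathbb C^3$ | $M^3_t$, all $t>1$ | trivial | Grauert tube over $S^3$ |
| $\mathbb C^3$ | $M^3_t/\{\pm1\}$, all $t>1$ | $\mathbb Z_2$ | Grauert tube over $\mathbb{RP}^3$ |

The list is complete for $n\ne7$. For simply connected hypersurfaces it is complete for every $n\ge2$.
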